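\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{times,amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\pc}{p_{\mathsf c}}
\newcommand{\bc}{\beta_{\mathsf c}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Uniqueness and Decay of Correlations in the Low-Temperature\\ Potts Model in High Dimensions}
\author{Claude}
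\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the translation-invariant phases of the nearest-neighbor ferromagnetic Potts model in high dimensions, at every temperature. A long-standing conjecture asserts that the random-cluster measure on $\Z^d$ is unique whenever $p\ne\pc$; equivalently, no further first-order transition occurs inside the ordered phase. For $d\ge3$ and $q\ge3$ this was known when $q$ is very large in terms of $d$, and otherwise only outside an unspecified countable set of $p$.

We prove the conjecture for all integers $q\ge3$ and all $d\ge d_0$, where $d_0$ is an absolute constant. In these dimensions the Potts model has exactly $q$ ergodic Gibbs measures below the critical temperature and exactly $q+1$ at it. Each of them has exponentially decaying correlations, and the pressure and magnetization are smooth throughout the ordered phase.

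The proof has a parallel in an idea that Blanca, Gheissari, Park and Zhang used on trees: uniqueness does not need a fully wired cutset, only enough wiring to reach the attractive fixed point of the tree recursion. We extend Gaussian domination to every ergodic Gibbs measure, and use it to turn contraction at that fixed point into subcriticality of a two-replica percolation.
\end{abstract}

\section{Introduction}

This paper concerns the ferromagnetic Potts model on $\Z^d$ and its random-cluster representation, at and below the critical temperature. On a finite graph $(V,E)$, the $q$-state Potts model at inverse temperature $\beta>0$ gives a coloring $\sigma\in[q]^V$ probability proportional to
\[
\exp\Big(\beta\sum_{xy\in E}\one\{\sigma_x=\sigma_y\}\Big).
\]
Opening each monochromatic edge independently with probability $p=1-e^{-\beta}$ yields the random-cluster model. It gives $\omega\subseteq E$ probability proportional to $p^{|\omega|}(1-p)^{|E\setminus\omega|}q^{c(\omega)}$, where $c(\omega)$ is the number of clusters. We refer to~\cite{Gri06} for background.

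On $\Z^d$, the free and wired boundary conditions produce the smallest and largest random-cluster measures, $\phi^0_{p,q}$ and $\phi^1_{p,q}$. Both acquire an infinite cluster at the same point $\pc=1-e^{-\bc}$. They coincide for $p<\pc$, and they differ at $\pc$ if the transition is discontinuous. The supercritical side is much less understood. It is conjectured (see~\cite[Section~5.3]{Gri06} and~\cite{Gri11}) that
\begin{equation}\label{eq:conj}
\phi^0_{p,q}=\phi^1_{p,q}\qquad\text{for every }p>\pc.
\end{equation}
A failure of~\eqref{eq:conj} would be a second first-order transition, between two ordered phases with the same symmetry. In spin language, \eqref{eq:conj} says that every translation-invariant Gibbs measure at $\beta>\bc$ is a mixture of the $q$ measures with monochromatic boundary conditions.

Convexity of the pressure gives~\eqref{eq:conj} for all but countably many $p$, and a contour argument gives it for $p$ close to $1$; see~\cite{Gri06,Pfi82}. Removing the countable set has required special structure. In the plane one can use duality~\cite{BDC12,CDIV14}. For $q=2$, Bodineau~\cite{Bod06} and Raoufi~\cite{Rao20} used tools specific to the Ising model. For $q$ large in terms of $d$, Pirogov--Sinai theory applies~\cite{Mar86,LMMRS91}.

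High dimensions have so far given only approximate information. Kesten and Schonmann~\cite{KS90} proved convergence to mean-field theory as $d\to\infty$. Biskup and Chayes~\cite{BC03} showed that the magnetization lies near a mean-field value, and deduced that the transition is discontinuous for $q\ge3$ and $d\ge d_0(q)$. Such estimates force any further jump of the magnetization to be small, but they do not force it to vanish. To our knowledge, \eqref{eq:conj} was open for the three-state model in every dimension $d\ge3$.

\subsection{Our results}

Our first theorem proves~\eqref{eq:conj} in high dimensions for all Potts models at once.

\begin{theorem}\label{thm:unique}
There is an absolute constant $d_0$ such that for every $d\ge d_0$, every integer $q\ge3$ and every $p\in(0,1)$,
\[
\phi^0_{p,q}=\phi^1_{p,q}\quad\text{if and only if}\quad p\ne\pc.
\]
\end{theorem}

The new content is uniqueness for $p>\pc$; the discontinuity at $\pc$ comes out of the same argument.

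The proof identifies all translation-invariant Gibbs measures, including those at the critical point. We call a translation-invariant Potts Gibbs measure a \emph{state}, and an ergodic one a \emph{pure state}. Let $\nu^a_\beta$ be the state obtained from the all-$a$ boundary condition, and $\nu^{\mathrm f}_\beta$ the one obtained from the free boundary condition.

\begin{theorem}\label{thm:states}
Let $d\ge d_0$ and $q\ge3$. The pure states of the $q$-state Potts model on $\Z^d$ are exactly
\begin{enumerate}[(i)]
\item $\nu^{\mathrm f}_\beta$, if $\beta<\bc$;
\item the $q+1$ distinct measures $\nu^{\mathrm f}_\beta,\nu^1_\beta,\dots,\nu^q_\beta$, if $\beta=\bc$;
\item the $q$ distinct measures $\nu^1_\beta,\dots,\nu^q_\beta$, if $\beta>\bc$.
\end{enumerate}
\end{theorem}

Our last theorem also excludes transitions of any higher finite order in the ordered phase.

\begin{theorem}\label{thm:decay}
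There is an absolute constant $c>0$ such that the following hold for $d\ge d_0$ and $q\ge3$.
\begin{enumerate}[(i)]
\item Let $\nu$ be a pure state at $\beta\ge\bc$. If $f_1$ and $f_2$ depend on the spins in finite sets $A$ and $B$ at $\ell^\infty$-distance $r\ge8d^2$, then
\[
|\Cov_\nu(f_1,f_2)|\le2\|f_1\|_\infty\|f_2\|_\infty\,(|A|+|B|)\,e^{-c\beta dr}.
\]
\item For every local function $f$ and every color $a$, the map $\beta\mapsto\nu^a_\beta(f)$ is $C^\infty$ on $(\bc,\infty)$. In particular, so are the magnetization and the pressure.
\end{enumerate}
\end{theorem}

For $\beta<\bc$, exponential decay holds in every dimension by~\cite{DRT19}. For $\beta>\bc$, results of this kind were available for the Ising model: see~\cite{DGR20} for the decay of truncated correlations, and the recent work~\cite{DG26} for analyticity of the magnetization.

\subsection{Proof ideas}

Theorem~\ref{thm:unique} is a lattice analogue of the solution by Blanca, Gheissari, Park and Zhang~\cite{BGPZ26} of H\"aggstr\"om's uniqueness conjecture on the wired regular tree. Earlier arguments there, such as~\cite{Jon99}, looked for a cutset all of whose vertices are connected to infinity. On a tree of degree $\Delta$ this requires $p\gtrsim(\log\Delta)/\Delta$. The insight of~\cite{BGPZ26} is that a positive density of wiring is enough. It places the tree recursion in the basin of its wired fixed point, and contraction at that point erases the boundary condition.

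Cutsets meet the same obstacle on $\Z^d$: for fixed $q$, the critical point is of order $1/d$, and just above it a constant fraction of the vertices lie in finite clusters. The recursion, however, has a mean-field counterpart. Put $\Delta=2d$ and $\lambda=\beta\Delta$. Written in terms of the probability $\theta$ of connecting to the boundary, the recursion of~\cite{BGPZ26} has the large-degree limit
\begin{equation}\label{eq:g}
g(\theta)=\frac{e^{\lambda\theta}-1}{e^{\lambda\theta}+q-1}.
\end{equation}
There is no exact recursion on $\Z^d$, and approximating by~\eqref{eq:g} leaves an error that does not vanish at fixed $d$. We remove this error in three steps.

\medskip\noindent\textbf{Reaching the fixed point.} \
We first show that the Gaussian domination inequality of~\cite{FSS76} passes from the torus to \emph{every} pure state. Biskup and Koteck\'y~\cite{BK06} made a related transfer for chessboard estimates. It follows that the color frequencies around a vertex are close to their means, with exceptions that are jointly very unlikely on any sufficiently spread-out set. The mean-field bound of~\cite{BC03}, in a form uniform in $q$, then places these means near an attractive fixed point of $g$. This is done in Section~\ref{sec:fields}.

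\medskip\noindent\textbf{Contraction as subcriticality.} \
To compare two pure states near the same ordered fixed point, we sample them independently. We then add random bonds so that the two samples can be exchanged on any finite cluster. This is cluster swapping; see~\cite{vdB93,CMR98,She05}. The states are equal if all clusters are finite. The branching rate of the bonds is at most $g'(\theta)$, which is the contraction rate on the tree, plus a correction from disagreements between two minority colors. The total is at most $\frac{17}{12}\log2<0.99$. Since only subcriticality is needed, a small error in this rate is harmless.

\medskip\noindent\textbf{From short paths to long paths.} \
The branching estimate fails at vertices with atypical surroundings, and it cannot be used on a long path that fills a region densely. In Section~\ref{sec:perc} we extract from any long path a Cantor-like family of segments of length $\Delta^2$, in the spirit of the tree embeddings of~\cite{Rat15}. The segments are short enough to see the treelike geometry of $\Z^d$, and long enough to pay for the entropy of their positions. Sections~\ref{sec:unique} and~\ref{sec:decay} then deduce the theorems.

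\begin{remark}
We do not prove~\eqref{eq:conj} in full. Both Gaussian domination and the swapping construction use the spin representation, so $q$ must be an integer. We have not tried to optimize $d_0$, and the value given by the proof is very large.
\end{remark}

\section{Local fields of pure states}\label{sec:fields}

In this section we show that every pure state is locally described by a fixed point of~\eqref{eq:g}. From now on $q\ge3$ is an integer and $C$ denotes an absolute constant that may change from line to line. We assume that $d$ exceeds an absolute constant; no requirement on $d$ will depend on $q$ or $\beta$. We set
\[
\Delta=2d,\qquad\lambda=\beta\Delta,\qquad\delta=\Delta^{-1/8}.
\]
Distances are measured in $\ell^\infty$.

\subsection{Preliminaries}

Let $P$ be the transition operator of simple random walk on $\Z^d$, and let $G=\sum_{t\ge0}P^t$. Both act coordinatewise on $\R^q$-valued functions, for which we write $\ip fh=\sum_xf_x\cdot h_x$. Represent the color $\sigma_x$ by the coordinate vector $s_x\in\R^q$, so that $\one\{\sigma_x=\sigma_y\}=s_x\cdot s_y$. The \emph{local field} $v_x=(Ps)_x$ lists the color frequencies among the neighbors of $x$. For $u\in\R^q$ put
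\[
\pi_u(a)=\frac{e^{u(a)}}{\sum_{b}e^{u(b)}}.
\]
To a state $\nu$ we attach its mean $m=\nu(s_0)$ and the distribution $\pi=\pi_{\lambda m}$.

Let $\theta^b(p)$ be the $\phi^b_{p,q}$-probability that the origin is in an infinite cluster. We use three standard facts. For the first see~\cite[Chapters~4 and~5]{Gri06} and~\cite{ACCN88}, and for the second see~\cite[Chapters~14 and~15]{Geo11}.

\begin{fact}\label{fact:rc}
Both $\theta^0$ and $\theta^1$ vanish for $p<\pc$ and are positive for $p>\pc$, and $\theta^1$ is right-continuous. We have $\phi^0_{p,q}=\phi^1_{p,q}$ if and only if $\theta^0(p)=\theta^1(p)$. If $\theta^1(p)=0$, the Potts Gibbs measure is unique.

Sample from $\phi^b_{p,q}$, give the infinite cluster (if any) color $a$, and color the finite clusters uniformly and independently. The result is a pure state $\nu^{b,a}$, with $m(a)=\frac1q+(1-\frac1q)\theta^b(p)$ and all other colors equally likely. Moreover $\nu^{1,a}=\nu^a_\beta$, and $\nu^{0,a}=\nu^{\mathrm f}_\beta$ if $\theta^0(p)=0$.
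\end{fact}

\begin{fact}\label{fact:var}
Every state is a mixture of pure states. The states are the translation-invariant measures that maximize $\mathrm{ent}(\nu)+\frac\lambda2\nu(s_0\cdot v_0)$, where $\mathrm{ent}$ is the entropy per site. The maximum is the pressure.
\end{fact}

\begin{fact}[Gaussian domination~\cite{FSS76}]\label{fact:gd}
For the Potts model on a torus of even side length and any $\R^q$-valued function $h$ on the torus,
\[
\E\exp\big(\lambda\ip{(1-P)h}{s}\big)\le\exp\Big(\frac\lambda2\ip h{(1-P)h}\Big).
\]
\end{fact}

\subsection{Gaussian domination for every pure state}

A pure state need not appear in any limit of torus measures, so Fact~\ref{fact:gd} does not apply to it directly. We transfer the inequality by averaging over the positions of many copies of $h$.

\begin{lemma}\label{lem:gd}
For every pure state $\nu$ and every finitely supported $f:\Z^d\to\R^q$,
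\[
\nu\big(e^{\ip f{s-m}}\big)\le\exp\Big(\frac1{2\lambda}\ip f{Gf}\Big).
\]
\end{lemma}

\begin{proof}
Fix a finitely supported $h$, and put $F=\lambda\ip{(1-P)h}s$ and $\mathcal E=\frac\lambda2\ip h{(1-P)h}$. We first show that
\begin{equation}\label{eq:localgd}
\nu(e^F)\le e^{\mathcal E}.
\end{equation}
For a large even $M$, let $I$ be the set of $x$ such that $x+\operatorname{supp}h$ and all its neighbors lie in $\{1,\dots,M\}^d$. Let $F_x$ be defined like $F$ with $h$ translated by $x$, and set
\[
Y=\log\Big(\frac1{|I|}\sum_{x\in I}e^{F_x}\Big).
\]
Tile the torus of side $kM$ by $k^d$ boxes of side $M$, and let $Y_i$ be the copy of $Y$ in the $i$-th box. Place one translate of $h$ in each box, at a position allowed by $I$. These translates are orthogonal for the form $\ip\cdot{(1-P)\,\cdot}$, so Fact~\ref{fact:gd} applied to their sum has right-hand side $e^{k^d\mathcal E}$. Averaging over all $|I|^{k^d}$ placements gives
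\[
\E_{\mathrm{torus}}\exp\Big(\sum_iY_i\Big)\le e^{k^d\mathcal E}.
\]
By the Gibbs property, the marginal of $\nu$ on $\{1,\dots,kM\}^d$ has density at most $\exp(C\lambda(kM)^{d-1})$ with respect to the torus measure. Jensen's inequality and translation invariance therefore give
\[
k^d\nu(Y)\le k^d\mathcal E+C\lambda(kM)^{d-1}.
\]
Letting $k\to\infty$ shows $\nu(Y)\le\mathcal E$. As $M\to\infty$, the variable $Y$ stays bounded and tends to $\log\nu(e^F)$ in probability, by ergodicity. This proves~\eqref{eq:localgd}.

Now let $\bar P=(1+P)/2$ and take $h=\frac1{2\lambda}\sum_{j<k}\bar P^jf$. Then $\lambda(1-P)h=f-\bar P^kf$ sums to zero, so $F=\ip{f-\bar P^kf}{s-m}$. Since $0\le\bar P\le1$, spectral calculus gives
\[
\mathcal E=\frac1{2\lambda}\ip{(1-\bar P^k)f}{G(1-\bar P^k)f}\le\frac1{2\lambda}\ip f{Gf}.
\]
Through translations, $\bar P$ also acts on $L^2(\nu)$ as a self-adjoint operator with spectrum in $[0,1]$. Its fixed vectors are translation invariant, hence constant. So the uniformly bounded variables $\ip{\bar P^kf}{s-m}$ tend to $0$ in $L^2(\nu)$. The lemma follows by letting $k\to\infty$ in~\eqref{eq:localgd}.
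\end{proof}

\subsection{Spins on thin sets}

\begin{definition}
A finite set $Z\subset\Z^d$ is \emph{thin} if $\ip f{PGPf}\le\Delta^{-1/2}\ip ff$ for every $f$ supported on $Z$. Given a pure state with mean $m$, a vertex $x$ is \emph{typical} for a configuration if $\|v_x-m\|_\infty\le\delta$, and \emph{atypical} otherwise.
\end{definition}

Subsets of thin sets are thin. Lemma~\ref{lem:families} supplies the thin sets we need, and shows in particular that singletons are thin. On a thin set, atypical vertices are rare and typical vertices behave like independent samples from $\pi$.

\begin{lemma}\label{lem:thin}
Let $\lambda\ge\log q$, let $\nu$ be a pure state, and let $Z$ be thin. Then
\begin{enumerate}[(i)]
\item $\nu(\text{every }x\in Z\text{ is atypical})\le\exp(-\frac14\lambda\Delta^{1/4}|Z|)$;
\item for every $a\in[q]^Z$,
\[
\nu(\sigma_Z=a\text{ and every }x\in Z\text{ is typical})\le e^{3\lambda\delta|Z|}\prod_{x\in Z}\pi(a_x).
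\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On this event there is a function $u$ supported on $Z$, each of whose values on $Z$ is plus or minus a coordinate vector, such that $\ip{Pu}{s-m}\ge\delta|Z|$. Fix $u$ and apply Lemma~\ref{lem:gd} to $f=tPu$ with $t=\lambda\delta\Delta^{1/2}$. By Markov's inequality and thinness, the probability for this $u$ is at most
\[
\exp\Big(-t\delta|Z|+\frac{t^2}{2\lambda}\Delta^{-1/2}|Z|\Big)=\exp\Big(-\frac12\lambda\Delta^{1/4}|Z|\Big).
\]
There are $(2q)^{|Z|}\le e^{2\lambda|Z|}$ choices of $u$, and the claim follows.

(ii) Let $e(Z)$ be the number of edges inside $Z$. Since $G\ge\frac12$ as a quadratic form, thinness gives $\|P\one_Z\|_2^2\le2\Delta^{-1/2}|Z|$. Hence
\begin{equation}\label{eq:edges}
\beta\,e(Z)=\frac\lambda2\ip{\one_Z}{P\one_Z}\le\lambda\delta^2|Z|.
\end{equation}
Condition on the spins outside $Z$, and let $u_x=\Delta^{-1}\sum_{y\sim x,\,y\notin Z}s_y$. The edges inside $Z$ contribute a factor between $1$ and $e^{\beta e(Z)}$ to the weight of each coloring. So the conditional probability of $\sigma_Z=a$ is at most $e^{\beta e(Z)}\prod_x\pi_{\lambda u_x}(a_x)$.

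We need only consider outside spins for which $\sigma_Z=a$ makes all of $Z$ typical. For these, $\|u_x-m\|_\infty\le\delta+\deg_Z(x)/\Delta$, where $\deg_Z(x)$ counts the neighbors of $x$ in $Z$. Also $\pi_{\lambda u_x}\le e^{2\lambda\|u_x-m\|_\infty}\pi$. The conditional probability is thus at most $e^{2\lambda\delta|Z|+5\beta e(Z)}\prod_x\pi(a_x)$, and~\eqref{eq:edges} completes the proof.
\end{proof}

\subsection{Locating the mean}

For a probability vector $m$ on $[q]$, let $H(m)$ be its entropy and put
\[
\Phi_\lambda(m)=H(m)+\frac\lambda2\|m\|_2^2.
\]
The next lemma is the mean-field bound of~\cite{BC03}. Measuring the local field in the maximum norm makes it uniform in $q$.

\begin{lemma}\label{lem:mf}
If $\lambda\ge\log q$, the mean of every pure state satisfies $\Phi_\lambda(m)\ge\max\Phi_\lambda-\lambda\delta$.
\end{lemma}

\begin{proof}
Taking product measures in Fact~\ref{fact:var} shows that the pressure is at least $\max\Phi_\lambda$. By Lemma~\ref{lem:thin}(i), the origin is atypical with probability at most $\delta$. Therefore
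\[
\nu(s_0\cdot v_0)\le\|m\|_2^2+\nu(\|v_0-m\|_\infty)\le\|m\|_2^2+2\delta.
\]
Since $\mathrm{ent}(\nu)\le H(m)$, the pressure is at most $\Phi_\lambda(m)+\lambda\delta$.
\end{proof}

The maximizers of $\Phi_\lambda$ correspond to attractive fixed points of $g$. We express the contraction there through the following kernel on pairs of colors:
\begin{equation}\label{eq:K}
K_{\mathrm{sw}}\big((a,a'),(b,b')\big)=\one\{a\ne a',\ b\ne b'\}\,\big(\one\{a=b\}+\one\{a'=b'\}\big).
\end{equation}
For a symmetric kernel $K$ on $[q]^2$, let $\|K\|_{\pi,\pi'}$ be the norm of the integral operator with kernel $K$ on $L^2(\pi\otimes\pi')$.

\begin{lemma}\label{lem:fp}
There are absolute constants $c_0,\delta_0\in(0,\frac12)$ with the following property. Call $(\lambda,m)$ admissible if $\lambda\ge\log q$ and $\Phi_\lambda(m)\ge\max\Phi_\lambda-\lambda\delta_0$. Let $(\lambda,m)$ be admissible and $\pi=\pi_{\lambda m}$.
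\begin{enumerate}[(i)]
\item Either $\|m\|_\infty\le\frac25$ or $\|m\|_\infty\ge\frac35$. If $\lambda=\log q$, the first alternative holds.
\item If $\|m\|_\infty\le\frac25$, then $\lambda\|\pi\|_\infty\le e^{-c_0\lambda}$.
\item Let $(\lambda',m')$ also be admissible, with $|\lambda-\lambda'|\le\delta_0$, and let $\pi'=\pi_{\lambda'm'}$. If $m(a)\ge\frac35$ and $m'(a)\ge\frac35$ for some $a$, then $\lambda\|K_{\mathrm{sw}}\|_{\pi,\pi'}\le e^{-c_0\lambda}$.
\end{enumerate}
\end{lemma}

This is a finite-dimensional statement, and we defer its proof to Appendix~\ref{app:fp}. We take $d$ so large that $\delta\le\delta_0$. For $\lambda\ge\log q$, Lemmas~\ref{lem:mf} and~\ref{lem:fp} then sort the pure states into two kinds. We call a pure state \emph{disordered} if $\|m\|_\infty\le\frac25$, and \emph{$a$-ordered} if $m(a)\ge\frac35$.

\section{Subcriticality of spin-dependent percolation}\label{sec:perc}

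The goal of this section is the following theorem. It says that a percolation built on two pure states is subcritical on $\Z^d$ whenever its branching approximation is subcritical with a margin. Its role is that of weak spatial mixing for typical boundary conditions in~\cite{BGPZ26}.

\begin{theorem}\label{thm:perc}
Let $\nu$ and $\nu'$ be pure states at $\beta$ and $\beta'$, with associated distributions $\pi$ and $\pi'$. Assume that $\lambda,\lambda'\ge\log q$ and $\lambda/2\le\lambda'\le2\lambda$, where $\lambda'=\beta'\Delta$. Sample $\sigma\sim\nu$ and $\sigma'\sim\nu'$ independently, and put $\tau_x=(\sigma_x,\sigma'_x)$. Given $\tau$, open each edge $xy$ independently with probability at most $\beta K(\tau_x,\tau_y)$, where $K\ge0$ is symmetric and
\[
\lambda\|K\|_{\pi,\pi'}\le e^{-c_0\lambda}.
\]
Then for every vertex $x$ and every $r\ge\Delta^2$,
\[
\pr(\text{the open cluster of $x$ reaches distance $r$ from $x$})\le e^{-c_0\lambda r/20}.
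\]
\end{theorem}

\subsection{Thin families of paths}

Put $n=\Delta^2$, and define
\[
\gamma_k=\lceil(3/2)^kn\rceil,\qquad r_0=n,\qquad r_k=2r_{k-1}+\gamma_k.
\]
Then $2^{-k}r_k=n+\sum_{j=1}^k2^{-j}\gamma_j\le5n$.

\begin{definition}
A \emph{$0$-family} rooted at $x$ is a self-avoiding path with $n$ edges starting at $x$. For $k\ge1$, a \emph{$k$-family} rooted at $x$ is the union of two $(k-1)$-families. One is rooted at $x$, the other is rooted at distance $r_k$ from $x$, and their vertex sets are at distance at least $\gamma_k$.
\end{definition}

Thus a $k$-family consists of $2^k$ disjoint paths.

\begin{lemma}\label{lem:families}
The following hold for every $k\ge0$.
\begin{enumerate}[(i)]
\item A self-avoiding path that starts at $x$ and reaches distance $r_k$ contains a $k$-family rooted at $x$.
\item There are at most $(\Delta^ne^{Cd\log\Delta})^{2^k}$ $k$-families rooted at $x$.
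\item The vertex set of a $k$-family is thin.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is clear for $k=0$. For $k\ge1$, stop the path at its first vertex $y$ at distance $r_k$ from $x$. Follow it from $x$ until it is at distance $r_{k-1}$ from $x$. Likewise, follow it backward from $y$ until it is at distance $r_{k-1}$ from $y$. The two pieces lie in balls at distance $\gamma_k$ from each other, and we apply induction to each.

(ii) The number $N_k$ of families satisfies $N_0\le\Delta^n$ and $N_k\le(2r_k+1)^dN_{k-1}^2$. Hence
\[
2^{-k}\log N_k\le n\log\Delta+d\sum_{j\ge1}2^{-j}\log(11n2^j)\le n\log\Delta+Cd\log\Delta.
\]

(iii) Let $\varrho_t=\max_zP^t(0,z)$. This is non-increasing in $t$, and
\[
\varrho_{2j}=P^{2j}(0,0)\le\min\{(2j/\Delta)^j,\ Cj^{-3}\}.
\]
The first bound follows by pairing opposite steps of a closed walk. For the second, write $P^{2j}(0,0)=\E(d^{-1}\sum_{i\le d}\cos\xi_i)^{2j}$ with independent uniform angles $\xi_i$. By Jensen's inequality over six-element sets of coordinates, this is at most the return probability on $\Z^6$. It follows that
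\begin{equation}\label{eq:tails}
\sum_{t\ge r}\varrho_t\le Cr^{-2}\quad(r\ge2),\qquad\sum_{t\ge12}\varrho_t\le n\varrho_{12}+Cn^{-2}\le C\Delta^{-4}.
\end{equation}

Recall that $PGP=\sum_{t\ge2}P^t$. First let $f$ be a unit vector supported on a single path of the family. Then $\ip f{P^tf}\le(n+1)\varrho_t$, so the terms with $t\ge12$ contribute at most $C\Delta^{-2}$. For $2\le t<12$, Jensen's inequality for the spectral measure of $f$ gives
\[
\ip f{P^tf}\le\ip f{P^2f}\le\ip f{P^{12}f}^{1/6}\le C\Delta^{-2/3}.
\]
So the block of $PGP$ indexed by one path has norm at most $C\Delta^{-2/3}$.

Next consider the entries between different paths. For each path and each $1\le j\le k$, there are $2^{j-1}$ paths that are first joined to it at level $j$. They lie at distance at least $\gamma_j$ from it. By~\eqref{eq:tails}, the symmetric nonnegative matrix formed by these entries has row sums, and hence norm, at most
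\[
\sum_{j\ge1}2^{j-1}(n+1)\,C\gamma_j^{-2}\le C/n.
\]
Finally, $C\Delta^{-2/3}+C/n\le\Delta^{-1/2}$ for large $d$.
\end{proof}

\subsection{Counting open families: Proof of Theorem~\ref{thm:perc}}

\begin{proof}[Proof of Theorem~\ref{thm:perc}]
Fix a $k$-family. It has $N=2^kn$ edges, and its vertex set $T$ is thin and has at most $2N$ elements. Let $U\subseteq T$ be the set of vertices that are atypical for $\sigma$ or for $\sigma'$. We bound the probability that the family is open according to the size of $U$. Throughout we use $\lambda\ge\log3>1$.

If $|U|\ge\delta N$, then one of the two samples has at least $\delta N/2$ atypical vertices in $T$. By Lemma~\ref{lem:thin}(i) and a union bound over subsets of $T$, this has probability at most
\begin{equation}\label{eq:many}
2\cdot4^N\exp\big(-\lambda\Delta^{1/8}N/16\big)\le\Delta^{-N}e^{-\lambda N}.
\end{equation}

Now fix $U_0\subseteq T$ with $|U_0|<\delta N$. Deleting $U_0$ leaves disjoint paths with $N'\ge(1-2\delta)N$ edges in total. Apply Lemma~\ref{lem:thin}(ii) to both samples on $T\setminus U_0$, and sum over their colors. A remaining path with $j$ edges contributes
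\[
\beta^j\ip1{K^j1}_{L^2(\pi\otimes\pi')}\le(\beta\|K\|_{\pi,\pi'})^j\le(e^{-c_0\lambda}/\Delta)^j.
\]
The prefactors from the lemma multiply to at most $e^{18\lambda\delta N}$. There are at most $(2e/\delta)^{\delta N}$ choices of $U_0$. So the probability that the family is open and $|U|<\delta N$ is at most
\begin{equation}\label{eq:few}
(2e/\delta)^{\delta N}e^{18\lambda\delta N}\big(e^{-c_0\lambda}/\Delta\big)^{(1-2\delta)N}\le\Delta^{-N}e^{-3c_0\lambda N/4},
\end{equation}
where we used that $\delta\log\Delta\to0$ as $d\to\infty$.

By Lemma~\ref{lem:families}(ii), at most $\Delta^N\exp(CN\Delta^{-1}\log\Delta)$ families are rooted at $x$. Together with~\eqref{eq:many}, \eqref{eq:few} and Lemma~\ref{lem:families}(i), this shows that the cluster of $x$ reaches distance $r_k$ with probability at most $e^{-c_0\lambda N/2}$. Given $r\ge n$, take the largest $k$ with $r_k\le r$. Then $r<r_{k+1}\le10N$, and the theorem follows.
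\end{proof}

\section{Uniqueness and classification of pure states}\label{sec:unique}

We apply Theorem~\ref{thm:perc} twice, once for each kind of pure state.

\subsection{Ordered states}

Let $\nu$ and $\nu'$ be $a$-ordered pure states at $\beta$ and $\beta'$, with $\lambda,\lambda'\ge\log q$ and $|\lambda-\lambda'|\le\delta_0$. Uniqueness needs only $\beta=\beta'$; the general case is used in Section~\ref{sec:decay}. Sample $\sigma\sim\nu$ and $\sigma'\sim\nu'$ independently. Given these, open each edge $xy$ independently with probability
\[
1-\exp\big(-\beta K_{\mathrm{sw}}(\tau_x,\tau_y)\big).
\]
By Lemmas~\ref{lem:mf} and~\ref{lem:fp}(iii), Theorem~\ref{thm:perc} applies. In particular, all open clusters are finite.

Fix a finite set $A$, and let $\cC$ be the union of the open clusters that meet $A$. Let $S$ be the involution that exchanges $\sigma_x$ and $\sigma'_x$ at every $x\in\cC$ and leaves the open edges unchanged. Write $\chi_{xy}(\sigma)=\one\{\sigma_x=\sigma_y\}$, and set
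\[
W=\sum_e\big(\chi_e(\sigma')\circ S-\chi_e(\sigma')\big).
\]
Then $|W|\le\Delta|\cC|$ and $W\circ S=-W$.

\begin{lemma}\label{lem:swap}
For every bounded function $F$ of the two samples and the open edges,
\[
\E[F\circ S]=\E\big[Fe^{(\beta'-\beta)W}\big].
\]
\end{lemma}

\begin{proof}
Put $D_x=s_x-s'_x$ and $\Sigma_x=s_x+s'_x$. Exchanging the colors at $x$ fixes $\Sigma_x$ and negates $D_x$. One checks from~\eqref{eq:K} that $K_{\mathrm{sw}}(\tau_x,\tau_y)=(D_x\cdot D_y)_+$, and that
\[
\chi_{xy}(\sigma)+\chi_{xy}(\sigma')=\tfrac12\big(\Sigma_x\cdot\Sigma_y+D_x\cdot D_y\big).
\]
In a finite box, given the spins outside, the joint weight of the spins and edges is a product over edges. The edge $xy$ contributes $e^{(\beta'-\beta)\chi_{xy}(\sigma')}$ times
\[
w_{\mathrm{closed}}=e^{\frac\beta2(\Sigma_x\cdot\Sigma_y-|D_x\cdot D_y|)}\qquad\text{or}\qquad w_{\mathrm{open}}=e^{\frac\beta2(\Sigma_x\cdot\Sigma_y+D_x\cdot D_y)}-w_{\mathrm{closed}}.
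\]
The weight $w_{\mathrm{closed}}$ is unchanged by an exchange at either endpoint, and $w_{\mathrm{open}}$ is unchanged by an exchange at both. All edges leaving $\cC$ are closed. So on the event $\{\cC=C_0\}$, for a finite set $C_0$, the map $S$ multiplies the weight by $e^{(\beta'-\beta)W}$. Apply the Gibbs property in a box containing $C_0$ and its neighbors, and sum over $C_0$.
\end{proof}

\begin{lemma}\label{lem:ordered}
If $\lambda\ge\log q$, there is at most one $a$-ordered pure state for each color $a$.
\end{lemma}

\begin{proof}
Let $\nu$ and $\nu'$ be two such states, and let $f$ depend on the spins in $A$. Since $f(\sigma)\circ S=f(\sigma')$, Lemma~\ref{lem:swap} with $\beta'=\beta$ gives $\nu'(f)=\nu(f)$.
\end{proof}

\subsection{Disordered states}

\begin{lemma}\label{lem:disordered}
Suppose that $\lambda\ge\log q$ and that $\nu$ is a disordered pure state. Then $\theta^0(p)=0$ and $\nu=\nu^{\mathrm f}_\beta$. Moreover, for $r\ge\Delta^2$,
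\begin{equation}\label{eq:freedecay}
\phi^0_{p,q}(\text{the cluster of $0$ reaches distance }r)\le e^{-c_0\lambda r/20}.
\end{equation}
\end{lemma}

\begin{proof}
Sample $\sigma\sim\nu$ and open each monochromatic edge with probability $p\le\beta$. This is the setting of Theorem~\ref{thm:perc}, with an unused second sample and $K=\one\{\sigma_x=\sigma_y\}$. The norm of this kernel is $\|\pi\|_\infty$, so the theorem applies by Lemma~\ref{lem:fp}(ii). In particular, all clusters are finite.

For a box $\Lambda$, reveal the spins and edges of all clusters that meet $\Lambda^c$. Let $\Lambda'\subseteq\Lambda$ be the set of remaining vertices. All edges leaving $\Lambda'$ are closed, and in the joint measure the weight of a closed edge does not depend on the spins. So the conditional law on $\Lambda'$ is the free random-cluster measure with uniformly and independently colored clusters. As $\Lambda\uparrow\Z^d$, also $\Lambda'\uparrow\Z^d$ almost surely. Hence the open edges have law $\phi^0_{p,q}$ and $\nu=\nu^{\mathrm f}_\beta$. The remaining claims now follow from Theorem~\ref{thm:perc}.
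\end{proof}

\subsection{The phase diagram: Proof of Theorems~\ref{thm:unique} and~\ref{thm:states}}

\begin{proof}[Proof of Theorems~\ref{thm:unique} and~\ref{thm:states}]
The case $\beta<\bc$ is contained in Fact~\ref{fact:rc}.

Suppose that $\lambda\ge\log q$ and $\theta^b(p)>0$. The pure state $\nu^{b,a}$ is not symmetric in the colors, so by Lemma~\ref{lem:disordered} it is not disordered. Its most likely color is $a$, so it is $a$-ordered. By Lemma~\ref{lem:fp}(i), this cannot happen at $\lambda=\log q$. Therefore $\theta^1=0$ at $\lambda=\log q$, and $\bc\Delta\ge\log q$.

Let $\beta>\bc$. Both $\nu^{0,a}$ and $\nu^{1,a}$ are $a$-ordered, so they are equal by Lemma~\ref{lem:ordered}. Hence $\theta^0(p)=\theta^1(p)$ and $\phi^0_{p,q}=\phi^1_{p,q}$. There is no disordered pure state, because $\theta^0(p)>0$. So the pure states are exactly $\nu^1_\beta,\dots,\nu^q_\beta$. Note also that $m(a)\ge\frac35$ gives $\theta^1(p)\ge\frac25$.

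It remains to treat $\beta=\bc$. By right-continuity, $\theta^1(\pc)\ge\frac25$. So $\bc\Delta>\log q$, and for each $a$ the state $\nu^a_{\bc}$ is the unique $a$-ordered pure state. For $\beta$ slightly below $\bc$, the unique Gibbs measure is disordered. By Lemma~\ref{lem:thin}(i), it gives the local event $\{\|v_0\|_\infty>\frac12\}$ probability at most $\delta$. A weak limit point as $\beta\uparrow\bc$ is a state at $\bc$ with the same bound. Each ordered pure state gives this event probability at least $1-\delta$, so the limit has a disordered pure component. By Lemma~\ref{lem:disordered}, this component is $\nu^{\mathrm f}_{\bc}$, it is the only disordered pure state, and $\theta^0(\pc)=0$. In particular $\phi^0_{\pc,q}\ne\phi^1_{\pc,q}$.
\end{proof}

\section{Decay of correlations and smoothness}\label{sec:decay}

\begin{proof}[Proof of Theorem~\ref{thm:decay}(i)]
We show that $c=c_0/20$ works. Let $\nu$ be ordered, and use Lemma~\ref{lem:swap} with $\nu'=\nu$. The function $F=f_1(\sigma')-f_1(\sigma)$ satisfies $F\circ S=-F$. Therefore
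\begin{equation}\label{eq:cov}
\Cov_\nu(f_1,f_2)=\E[Ff_2(\sigma')]=\frac12\E\big[F\cdot\big(f_2(\sigma')-f_2(\sigma')\circ S\big)\big].
\end{equation}
The integrand vanishes unless $\cC$ meets $B$. By Theorem~\ref{thm:perc}, the covariance is at most $2\|f_1\|_\infty\|f_2\|_\infty|A|e^{-c_0\lambda r/20}$ in absolute value.

The remaining pure state is $\nu^{\mathrm f}_{\bc}$, for which we use the usual monotone coupling. Sample $\omega\sim\phi^0_{\pc,q}$, color its clusters, and condition on the clusters that meet $A$ and on their colors. Let $X$ be their vertex set. The rest of $\omega$ has the free law on $\Z^d\setminus X$, which is dominated by $\phi^0_{\pc,q}$. Couple it monotonically with a fresh sample $\tilde\omega\sim\phi^0_{\pc,q}$, revealing the $\tilde\omega$-clusters of $X$ one edge at a time. When this exploration ends, its boundary is closed in both configurations. We can then take them to agree, with the same colors, on the unexplored vertices.

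The coloring of $\tilde\omega$ is independent of $f_1$. It gives $f_2$ the same value as the coloring of $\omega$, unless $X$ reaches distance $r/2$ from $A$ or the $\tilde\omega$-clusters of $B$ reach distance $r/2$ from $B$. By~\eqref{eq:freedecay}, this has probability at most $(|A|+|B|)e^{-c_0\lambda r/40}$. Since $\lambda=2\beta d$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}(ii)]
Fix $\beta>\bc$ and let $\beta'=\beta+t$ with $|t|$ small. Take $\nu=\nu^a_\beta$ and $\nu'=\nu^a_{\beta'}$. Let $f$ depend on the spins in $A$, and put $F=f(\sigma')-f(\sigma)$. Both $F$ and $W$ change sign under $S$. Lemma~\ref{lem:swap}, applied to $F/(1+e^{tW})$, thus gives $\E[Fe^{tW}/(1+e^{tW})]=0$. Equivalently,
\[
\nu^a_{\beta+t}(f)-\nu^a_\beta(f)=-\E[F\tanh(tW/2)].
\]
By Theorem~\ref{thm:perc}, the radius of $\cC$ has an exponential tail uniformly for small $t$. So all moments of $W$ are uniformly bounded. It follows first that $\nu^a_{\beta+t}\to\nu^a_\beta$ locally as $t\to0$, and hence that the joint law of the spins and edges converges locally. Dividing by $t$ and using uniform integrability, we obtain
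\begin{equation}\label{eq:derivative}
\frac{d}{d\beta}\nu^a_\beta(f)=-\frac12\E[FW]\Big|_{t=0}=\sum_e\Cov_{\nu^a_\beta}(f,\chi_e).
\end{equation}
The last equality is~\eqref{eq:cov} summed over $f_2=\chi_e$.

Let $\kappa_k(e_1,\dots,e_k)$ be the joint cumulant of $f,\chi_{e_1},\dots,\chi_{e_k}$ under $\nu^a_\beta$. Cumulants are polynomials in moments, so~\eqref{eq:derivative} yields
\[
\frac d{d\beta}\kappa_k(e_1,\dots,e_k)=\sum_e\kappa_{k+1}(e_1,\dots,e_k,e).
\]
Suppose the union of the $k+1$ supports has diameter $L$. Then the functions split into two groups whose supports are at distance at least $L/k-O_f(1)$. The cumulant would vanish if the groups were independent, and by part~(i) their mixed moments factorize up to an exponentially small error. Hence $|\kappa_k|\le C'e^{-c'L}$, with constants depending only on $f$, $k$ and $d$. So each series $\sum_{e_1,\dots,e_k}\kappa_k$ converges uniformly on $(\bc,\infty)$, and by induction it is the $k$-th derivative of $\nu^a_\beta(f)$.

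Finally, all states at $\beta>\bc$ have the same energy by Theorem~\ref{thm:states}. So the pressure is differentiable with derivative $d\cdot\nu^a_\beta(\chi_e)$, and it is smooth as well.
\end{proof}

\appendix

\section{Fixed point analysis: Proof of Lemma~\ref{lem:fp}}\label{app:fp}

We use the classical description of the maximizers of $\Phi_\lambda$; see~\cite{EW90} and~\cite{BC03}.

\begin{fact}\label{fact:cwp}
Let $\lambda_q=\frac{2(q-1)}{q-2}\log(q-1)$. The uniform vector maximizes $\Phi_\lambda$ if and only if $\lambda\le\lambda_q$. For $\lambda\ge\lambda_q$, the largest fixed point $\theta$ of~\eqref{eq:g} satisfies $\theta\ge\frac{q-2}{q-1}$, and the $q$ permutations of
\[
\Big(\frac{1+(q-1)\theta}q,\frac{1-\theta}q,\dots,\frac{1-\theta}q\Big)
\]
are maximizers. There are no other maximizers, and each satisfies $\pi_{\lambda m}=m$.
\end{fact}

We first bound the branching rates at the exact maximizers.

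\begin{lemma}\label{lem:exact}
Let $m$ maximize $\Phi_\lambda$. If $m$ is uniform, then $\lambda\|m\|_\infty\le\frac43\log2$. Otherwise $\|m\|_\infty\ge\frac23$ and $\lambda\|K_{\mathrm{sw}}\|_{m,m}\le\frac{17}{12}\log2$. Both bounds are smaller than $0.99$.
\end{lemma}

\begin{proof}
With $t=\log(q-1)\ge\log2$, we have $\lambda_q/q=t/\sinh t\le\frac43\log2$. This proves the first claim.

For the second, let color $1$ be dominant and put $x=e^{\lambda\theta}\ge(q-1)^2\ge4$. With $b=1/(x+q-1)$, the fixed point equation gives $\theta=(x-1)b$ and $m=(xb,b,\dots,b)$. In particular $m(1)\ge\frac{q-1}q\ge\frac23$.

The kernel $K_{\mathrm{sw}}$ is supported on pairs of distinct colors. Split these pairs into two classes, according to whether or not they contain color $1$. On functions that are constant on each class, the operator acts by the matrix
\[
b^2\begin{pmatrix}qx&q-2\\2x&2(q-2)\end{pmatrix}.
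\]
Its upper left entry, multiplied by $\lambda$, is exactly $g'(\theta)$. We apply the Schur test with the function equal to $1$ on the first class and $\frac34$ on the second:
\[
\|K_{\mathrm{sw}}\|_{m,m}\le b^2\max\Big\{qx+\tfrac34(q-2),\ \tfrac83x+2(q-2)\Big\}.
\]
The first term is the larger, since $4(q-\frac83)\ge\frac54(q-2)$ for $q\ge3$. Using $\lambda=(\log x)/((x-1)b)$, we obtain
\[
\lambda\|K_{\mathrm{sw}}\|_{m,m}\le\psi(x):=\frac{\big(qx+\frac34(q-2)\big)\log x}{(x-1)(x+q-1)}.
\]
The function $\psi$ decreases for $x\ge(q-1)^2$, because there
\[
\frac{x\psi'(x)}{\psi(x)}\le\frac1{\log x}-\frac1{x-1}-\frac x{x+\sqrt x}=\frac1{\log x}-1+\frac{\sqrt x-2}{x-1}\le\frac1{\log4}-\frac34<0.
\]
Finally,
\[
\psi\big((q-1)^2\big)=\frac{\lambda_q}q\Big(1+\frac{3(q-2)}{4q(q-1)^2}\Big)\le\frac43\log2\cdot\frac{17}{16}=\frac{17}{12}\log2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fp}]
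Let $\eps=1/200$ and $\lambda_0=\eps^{-1}\log(2/\eps)$. We require $\delta_0\le\eps/2$ and $c_0\le1/5$.

\medskip\noindent\textbf{Case 1}: $\lambda\ge\lambda_0$. Let $(\lambda,m)$ be admissible. Put $z=\|m\|_\infty$, and let $u$ be the total mass of the coordinates of $m$ that are at least $\eps$. There are at most $1/\eps$ such coordinates, so
\[
H(m)\le\log(2/\eps)+(1-u)\log q,\qquad\|m\|_2^2\le zu+\eps.
\]
Set $\ell=(\log q)/\lambda$ and $M=\max\{\ell,\frac12\}$. The uniform vector and a point mass show that $\max\Phi_\lambda\ge\lambda M$. Admissibility then gives $M\le(1-u)\ell+zu/2+2\eps$, that is,
\[
(1-u)(M-\ell)+u\big(M-\tfrac12\big)+\tfrac12u(1-z)\le2\eps.
\]
All three terms on the left are nonnegative.

If $z\le\frac12$, then $u\le8\eps$. Hence $z\le8\eps$ and $\ell\ge\frac12-4\eps$, and so
\[
\|\pi\|_\infty\le e^{\lambda z}/q\le e^{-2\lambda/5}.
\]
If $z=m(a)>\frac12$, then $u>\frac12$. Hence $z\ge1-8\eps$ and $\ell\le\frac12+4\eps$. In particular $\lambda\ne\log q$, and
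\[
1-\pi(a)\le qe^{-\lambda(2z-1)}\le e^{-2\lambda/5}.
\]
This proves (i) and (ii) for $\lambda\ge\lambda_0$.

For (iii), assume $\lambda\ge\lambda_0+1$, so that the last bound also applies to $(\lambda',m')$. The kernel $K_{\mathrm{sw}}$ is at most $2$ and is supported on pairs of distinct colors. Therefore
\[
\lambda\|K_{\mathrm{sw}}\|_{\pi,\pi'}\le2\lambda\big(1-\pi(a)+1-\pi'(a)\big)\le6\lambda e^{-2\lambda/5}\le e^{-\lambda/5}.
\]

\medskip\noindent\textbf{Case 2}: $\lambda\le\lambda_0+1$. Since $\log q\le\lambda$, only finitely many $q$ occur. We claim that for small enough $\delta_0$, all three conclusions hold with $0.99$ in place of $e^{-c_0\lambda}$. If not, there are counterexamples with a fixed $q$ and $\delta_0\to0$. Along a subsequence, $\lambda$ and $\lambda'$ converge to a common limit, and $m$ and $m'$ converge to maximizers for that limit.

Each maximizer has largest coordinate at most $\frac13$ or at least $\frac23$. Since $\lambda_q>\log q$, the only maximizer at $\lambda=\log q$ is uniform. In the setting of (iii), the two limits have the same dominant color, so they coincide. All the quantities involved are continuous, so each possible failure contradicts Lemma~\ref{lem:exact} or these observations. This proves the claim, and it remains to choose $c_0$ with $e^{-c_0(\lambda_0+1)}\ge0.99$.
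\end{proof}

\end{document}
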